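\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbf R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\bA}{\mathbb A}
\newcommand{\bG}{\mathbb G}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\ef}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{Well-posedness for the compressible Navier-Stokes equations in the full range of critical Besov spaces and at the endpoint}
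\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the barotropic Navier-Stokes equations with density dependent viscosities have a unique local solution when the density perturbation and the momentum belong to $\dot B^{N/p}_{p,1}\times\dot B^{N/p-1}_{p,1}$, for every $1<p<\infty$ and for large data away from vacuum. This was known for $p<2N$. We also obtain an endpoint theorem of Koch-Tataru type: it is enough that the density has Dini mean oscillation and that the momentum is the divergence of a field of Dini mean oscillation. Norm inflation occurs for $p=\infty$, and the Dini condition on the momentum is sharp for solutions with a Lipschitz flow.
\end{abstract}

\section{Introduction}

We study the Cauchy problem for a barotropic viscous fluid filling $\R^N$, $N\ge2$:
\begin{equation}\label{CNS}
\left\{\begin{array}{l}
\p_t\rho+\dv(\rho u)=0,\\
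\p_t(\rho u)+\dv(\rho u\otimes u)-\dv(2\mu(\rho)D(u))-\na(\lambda(\rho)\dv u)+\na P(\rho)=0,\\
(\rho,\rho u)|_{t=0}=(\rho_0,m_0).
\end{array}\right.
\end{equation}
The unknowns are the density $\rho$ and the velocity $u$, and $D(u)$ is the symmetric part of $\na u$. The functions $P,\mu,\lambda$ are smooth on $(0,\infty)$, with $\mu>0$ and $\lambda+2\mu>0$. Note that the initial condition is imposed on the momentum $\rho u$.

The theory of smooth solutions goes back to Nash \cite{Nash} and Matsumura and Nishida \cite{MN}. For rough data one is guided by the transformation
\begin{equation}\label{scal}
(\rho,u)\longmapsto\big(\rho(\Lambda^2t,\Lambda x),\ \Lambda u(\Lambda^2t,\Lambda x)\big),
\end{equation}
which preserves \eqref{CNS} if $P$ is replaced by $\Lambda^2P$. Spaces invariant under it are called critical. The incompressible equations are well-posed in $\dot B^{N/p-1}_{p,1}$ for all $p<\infty$ \cite{Can} and for small data in $BMO^{-1}$ \cite{KT}, and they are ill-posed in the Besov spaces with $p=\infty$ \cite{BP,Wang}.

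The compressible theory was started by Danchin \cite{D00,D01}, who considered data $(\rho_0-\bar\rho,u_0)$ in
\[
\cB_p=\dot B^{\frac Np}_{p,1}\times\big(\dot B^{\frac Np-1}_{p,1}\big)^N,
\]
where $\bar\rho>0$ is a constant. Chen, Miao and Zhang \cite{CMZ} proved existence and uniqueness for $1<p\le N$, with density dependent viscosities and with $\rho_0$ only bounded away from zero. Using Lagrangian coordinates, Danchin \cite{D14} extended this to $1<p<2N$. He also treated larger $p$ for the Lagrangian system when $\rho_0-\bar\rho$ is a small multiplier of $\dot B^{N/p-1}_{p,1}$. For constant viscosities and $p<2N$, continuity of the solution map was proved by Guo, Yang and Zhang \cite{GYZ} and by Dong, Li, Li and Yang \cite{DLLY}. The range $p<2N$ is regarded as optimal, since the problem for $(\rho-\bar\rho,u)$ is ill-posed in $\cB_p$ for $p>2N$ \cite{CMZ15} and for $p=2N$ \cite{IO}.

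Our aim is to show that this threshold comes from the choice of the unknown. For $p<2N$, multiplication by $\rho_0$ is an isomorphism of $\dot B^{N/p-1}_{p,1}$, so it makes no difference whether one prescribes $u_0$ or $m_0=\rho_0u_0$. For $p\ge2N$ this product law fails. We prove that for the conserved variables $(\rho,\rho u)$ there is no restriction on $p<\infty$.

\begin{Definition}
A Lipschitz solution of \eqref{CNS} on $[0,T]$ is a pair $(\rho,u)$ such that $\rho>0$,
\[
\rho,\ 1/\rho\in L^\infty((0,T)\times\R^N),\qquad u\in L^2(0,T;L^\infty),\qquad \na u\in L^1(0,T;L^\infty),
\]
and \eqref{CNS} holds weakly, with test functions in $C_c^\infty([0,T)\times\R^N)$.
\end{Definition}

\begin{Theorem}\label{T1}
Let $1<p<\infty$, $(\rho_0-\bar\rho,m_0)\in\cB_p$ and $\rho_0\ge c_0>0$. There is $T>0$ with the following properties.

(a) {\bf Existence:} \eqref{CNS} has a Lipschitz solution on $[0,T]$ with
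\[
(\rho-\bar\rho,\rho u)\in C([0,T];\cB_p),\qquad u\in L^1\big(0,T;\dot B^{\frac Np+1}_{p,1}\big),\qquad\rho\ge c_0/2 .
\]

(b) {\bf Uniqueness:} there is no other Lipschitz solution on $[0,T]$ with these data.

(c) {\bf Continuity:} if $p>N$, the solution exists on $[0,T]$ for all data in a neighbourhood of the given one, and $(\rho_0-\bar\rho,m_0)\mapsto(\rho-\bar\rho,\rho u)$ is continuous from this neighbourhood to $C([0,T];\cB_p)$.
\end{Theorem}

We can also reach an endpoint. For a set $Q$, let $\langle h\rangle_Q$ be the mean of $h$ on $Q$ and $[h]_Q=\langle|h|^2\rangle_Q^{1/2}$. Put
\[
\osc(h;x,r)=\big[h-\langle h\rangle_{B(x,r)}\big]_{B(x,r)},\qquad \omega_h(r)=\sup_x\osc(h;x,r).
\]
The space $\cD$ of functions of Dini mean oscillation, and the space $\cD^{-1}$, are defined by the norms
\[
\|h\|_{\cD}=\|h\|_\infty+\int_0^1\omega_h(r)\frac{dr}r,\qquad
\|m\|_{\cD^{-1}}=\inf\big\{\|f_0\|_{\cD}+\|f\|_{\cD}:\ m=f_0+\dv f\big\}.
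\]
These are inhomogeneous versions of critical spaces, as $\int_0^\infty\omega_h\,dr/r$ is dilation invariant. Replacing the integral by a supremum leads to $BMO$ and $BMO^{-1}$. For every $p<\infty$ we have
\begin{equation}\label{chain}
\cB_p\hookrightarrow\cD\times\cD^{-1}\hookrightarrow B^0_{\infty,1}\times B^{-1}_{\infty,1}.
\end{equation}

\begin{Theorem}\label{T2}
Let $(\rho_0,m_0)\in\cD\times\cD^{-1}$ and $\rho_0\ge c_0>0$. There is $T>0$ with the following properties.

(a) {\bf Existence:} \eqref{CNS} has a Lipschitz solution with $(\rho,\rho u)\in C([0,T];\cD\times\cD^{-1})$ and $\rho\ge c_0/2$.

(b) {\bf Uniqueness:} there is no other Lipschitz solution on $[0,T]$ with these data.

(c) {\bf Continuity:} the solution exists on $[0,T]$ for all data in a neighbourhood of the given one, and $(\rho_0,m_0)\mapsto(\rho,\rho u)$ is continuous from this neighbourhood to $C([0,T];\cD\times\cD^{-1})$.
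\end{Theorem}

Theorem \ref{T1} is false for $p=\infty$, and the Dini condition in Theorem \ref{T2} cannot be weakened. Below, $\Delta_j$ are the Littlewood-Paley blocks.

\begin{Theorem}\label{T3}
Let $\rho_0=\bar\rho$.

(a) For every $\ve>0$ there are a Schwartz field $m_0$ and a time $t_*\in(0,\ve)$ such that \eqref{CNS} has a unique Lipschitz solution on $[0,t_*]$, and
\[
\|m_0\|_{\dot B^{-1}_{\infty,1}}\le\ve,\qquad\sum_{j\ge0}2^{-j}\|\Delta_j(\rho u)(t_*)\|_\infty\ge\ve^{-1}.
\]

(b) Let $\omega$ be a bounded, continuous, concave, nondecreasing function on $[0,\infty)$ with $\omega(0)=0$ and $\int_0^1\omega(r)\,dr/r=\infty$. There is a bounded field $f$ with $|f(x)-f(x')|\le\omega(|x-x'|)$ such that \eqref{CNS} with $m_0=\dv f$ has no Lipschitz solution on any time interval.
\end{Theorem}

\begin{Remark}\rm
Theorem \ref{T1} also gives new results for a prescribed velocity. Let $\rho_0-\bar\rho\in\dot B^{N/q}_{q,1}$ and $u_0\in\dot B^{N/p-1}_{p,1}$, with $1<p,q<\infty$ and $\frac1p+\frac1q>\frac1N$. Bony's decomposition shows that $(\rho_0-\bar\rho,\rho_0u_0)\in\cB_{\max(p,q)}$, so existence and uniqueness hold for all such pairs. The possibility of passing $p=2N$ for the velocity in this way was raised in \cite{D14}. For constant viscosities, Haspot \cite{H09} obtained existence when moreover $0\le\frac1p-\frac1q\le\frac1N$, and uniqueness when in addition $\frac1p+\frac1q\ge\frac2N$.
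\end{Remark}

\begin{Remark}\rm
Theorem \ref{T2} requires neither decay at infinity nor any positive order of smoothness of the density. For instance, it applies to $\rho_0=2+\sum_{k\ge1}k^{-3}\cos(2^kx_1)$ with any bounded $u_0$. Indeed $L^\infty\subset\cD^{-1}$, as one sees by writing $m=(1-\Delta)(1-\Delta)^{-1}m$. Theorem \ref{T3}(b) concerns the momentum and Lipschitz solutions only. It does not exclude a theory with less regular flows, nor one for special discontinuous densities as in \cite{DFP}.
\end{Remark}

We use the Lagrangian formulation of \cite{D14}, but we never divide by the density, and we use no product law in spaces of negative regularity. Instead we integrate the momentum equation in time. Since the viscous tensor is symmetric, the integrated equation has an energy estimate which controls the velocity in $L^2_{t,x}$ and the deformation gradient in $L^\infty_tL^2_x$ by the antiderivative of $m_0$. Localized to a ball of radius $r$, this is an estimate of Koch-Tataru type for $t\le r^2$. For $t\ge r^2$ we approximate the velocity by affine maps, which solve the frozen equation whatever the density is. The outcome is a pointwise bound for the mean oscillation of the solution, from which both Theorems \ref{T1} and \ref{T2} follow.

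Several ingredients have a history. Integration in time is a classical device in viscoelasticity \cite{And,Pego}. The affine approximation is the method of Campanato and Caffarelli \cite{Camp,Caf}, and gradient bounds for linear parabolic equations with Dini mean oscillation coefficients can be found in \cite{DEK}. Our envelopes are a spatially localized form of the frequency envelopes used in \cite{GYZ}. The momentum was used for the low frequencies in \cite{GSY}, and for radial weak solutions with $m_0\in bmo^{-1}$ in \cite{H19}. The Lam\'e system with a rough density was studied in \cite{Xu}. The mechanism behind Theorem \ref{T3}(a) is the transfer from high to low frequencies of \cite{BP,Wang}.

The paper is organized as follows. Section 2 presents the functional spaces, and Section 3 the Lagrangian formulation. Sections 4 and 5 contain the energy estimate and the pointwise estimates for the linearized momentum equation. Existence is proved in Section 6, uniqueness and continuity in Section 7, and Theorem \ref{T3} in Section 8.

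\section{Mean oscillation and the functional spaces}

Let $\varphi\ge0$ be smooth, radial and supported in $\{\frac34\le|\xi|\le\frac83\}$, with $\sum_j\varphi(2^{-j}\xi)=1$ for $\xi\ne0$. Set $\Delta_j=\varphi(2^{-j}D)$ and $\|h\|_{\dot B^s_{p,1}}=\sum_j2^{js}\|\Delta_jh\|_p$. For $p<\infty$, $\dot B^{N/p}_{p,1}$ is realized as an algebra of continuous functions vanishing at infinity; see \cite{BCD}. Our conventions are $(\na v)_{ij}=\p_jv^i$ and $(\dv f)^i=\sum_j\p_jf_{ij}$.

The square of $\osc(h;x,r)$ is half the mean of $|h(y)-h(y')|^2$ over $B(x,r)\times B(x,r)$. This gives the rules
\begin{gather}
\osc(h;x,r)\le(r'/r)^{N/2}\osc(h;x',r')\quad\text{if }B(x,r)\subset B(x',r'),\label{o1}\\
\osc\Gamma(h)\le{\rm Lip}(\Gamma)\osc h,\qquad\osc(hk)\le\|h\|_\infty\osc k+\|k\|_\infty\osc h,\label{o2}\\
\osc(h\circ X^{-1};X(y),r)\le C\osc(h;y,2r)\quad\text{if }\|\na X-I\|_\infty\le\tfrac12 .\label{o3}
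\end{gather}
For $N<p<\infty$ and a function $e$ on $\R^N\times(0,\infty)$ we write
\[
\|e\|_{Z_p}=\int_0^\infty r^{-N/p}\|e(\cdot,r)\|_p\frac{dr}r .
\]
The next lemma is classical; compare \cite{Sp,Dor}.

\begin{Lemma}\label{L21}
(a) If $h\in\cD$ and $0<R\le1$, then
\[
|h(x)-h(x')|\le C\int_0^{4|x-x'|}\omega_h\frac{dr}r,\qquad
\|h\|_{\cD}\le C\int_0^R\omega_h\frac{dr}r+C_R\sup_x[h]_{B(x,1)} .
\]
(b) If $N<p<\infty$ and $h$ is bounded, then
\[
\|h\|_{\dot B^{N/p}_{p,1}}\sim\|\osc h\|_{Z_p}\sim\int_0^\infty r^{-N/p}\sup_{|z|\le r}\|h(\cdot+z)-h\|_p\frac{dr}r .
\]
(c) The embeddings \eqref{chain} hold.
\end{Lemma}

\pf Summing the differences of the means on dyadic balls, we get from \eqref{o1} that $|h(x)-\langle h\rangle_{B(x,r)}|\le C\int_0^{2r}\omega_h\,d\sigma/\sigma$. This implies (a).

In (b), the equivalence of the first and third quantities is the usual characterization by differences. The second is bounded by the third by Minkowski's inequality, since $p\ge2$. The kernel of $\Delta_j$ has mean zero and decays rapidly, so
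\[
|\Delta_jh(x)|\le C\sum_{k\ge0}2^{-k}\osc(h;x,2^{k-j}).
\]
As $N/p<1$, this bounds the first quantity by the second. It also shows that $\cD\hookrightarrow B^0_{\infty,1}$.

Finally, \eqref{o1} gives $\omega_h(r)\le Cr^{-N/p}\|\osc(h;\cdot,2r)\|_p$, so $\dot B^{N/p}_{p,1}\hookrightarrow\cD$ for $p>N$. Since $\cB_p$ increases with $p$ and $m=\dv(\na\Delta^{-1}m)$, (c) follows.\ef

Throughout the paper we fix exponents $0<\delta<\gamma<1$. In the proof of Theorem \ref{T1} with $p>N$ we take $\delta>N/p$. We write $m_0=f_0+\dv f$ and call $\bd=(\rho_0,f_0,f)\in\cD$ the datum.

\begin{Definition}
The envelope of $\bd$ is
\[
e(x,r)=r^\delta\|f_0\|_\infty+\int_r^\infty\Big(\frac r\sigma\Big)^\delta\osc(\bd;x,\sigma)\frac{d\sigma}\sigma .
\]
We also set $E(x,r)=\int_0^re(x,\sigma)\frac{d\sigma}\sigma$, $\ \bar e(r)=\sup_xe(x,r)$ and $\bar E(r)=\int_0^r\bar e(\sigma)\frac{d\sigma}\sigma$.
\end{Definition}

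We shall constantly use that
\begin{equation}\label{slow}
e(x,r')\le(r'/r)^\delta e(x,r)\quad\text{for }r'\ge r .
\end{equation}
In particular $\bar e\le\bar E$. Note also that the difference of two envelopes is bounded by the envelope of the difference of the data.

\begin{Lemma}\label{L23}
(a) $\osc\bd\le Ce$, and $\osc f_\epsilon\le Ce$ for the standard mollifications $f_\epsilon$ of $f$.

(b) $\bar E(1)\le C\|\bd\|_{\cD}$. In particular $\bar E(r)\to0$ as $r\to0$.

(c) If $f_0=0$ and $0<N/p<\delta$, then
\[
\|e\|_{Z_p}+\|E\|_{Z_p}+\sup_{r>0}r^{-N/p}\|E(\cdot,r)\|_p\le C_p\|(\rho_0-\bar\rho,f)\|_{\dot B^{N/p}_{p,1}} .
\]
\end{Lemma}

\pf The first bound follows from \eqref{o1}. For $r\ge\epsilon$ we have $\osc(f_\epsilon;x,r)\le C\osc(f;x,2r)$. For $r<\epsilon$ we have $\osc(f_\epsilon;x,r)\le r\sup_{B(x,r)}|\na f_\epsilon|\le C(r/\epsilon)\osc(f;x,2\epsilon)$. In both cases \eqref{slow} gives (a). Parts (b) and (c) follow from Minkowski's inequality, Fubini's theorem and Lemma \ref{L21}(b).\ef

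\begin{Lemma}\label{L24}
Let $\bd_n\to\bd$ in $\cD$, with envelopes $e_n$. Let $X_n$ be maps with $\|\na X_n-I\|_\infty\le\frac12$ and $\sup_n\|X_n-{\rm id}\|_\infty<\infty$. Suppose that bounded functions $h_n$ converge uniformly and that
\[
\osc(h_n;X_n(y),r)\le Me_n(y,r)\quad\text{for all }n,y,r .
\]
Then $h_n$ converges in $\cD$. If moreover $f_{0,n}=0$, $0<N/p<\delta$, $\|e\|_{Z_p}<\infty$ and $\|\bd_n-\bd\|_{\dot B^{N/p}_{p,1}}\to0$, then $h_n$ also converges in the seminorm of $\dot B^{N/p}_{p,1}$.
\end{Lemma}

\pf By Lemma \ref{L23}(b), $\bar e_n\to\bar e$ in $L^1((0,1),dr/r)$. So $\int_0^R\omega_{h_n}dr/r\to0$ as $R\to0$, uniformly in $n$, and Lemma \ref{L21}(a) shows that $h_n$ is a Cauchy sequence in $\cD$.

In the second case $e_n\to e$ in $Z_p$. Hence the $Z_p$ norm of the part of $e_n$ outside $\{|x|\le R,\ R^{-1}\le r\le R\}$ tends to $0$ as $R\to\infty$, uniformly in $n$. By the assumptions on $X_n$, the same is true of $\osc h_n$. Inside this set $\osc(h_n-h_k)\to0$ uniformly as $n,k\to\infty$. We conclude by Lemma \ref{L21}(b).\ef

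\section{The Lagrangian formulation}

For $\varrho>0$ and a matrix $F$ with $J=\det F>0$, define a tensor $\bA(\varrho,F)$ and a matrix $\bG(\varrho,F)$ by
\begin{align*}
\bA(\varrho,F)\xi:\zeta&=2J\mu(\varrho/J)\sym(\xi F^{-1}):\sym(\zeta F^{-1})+J\lambda(\varrho/J)\tr(\xi F^{-1})\tr(\zeta F^{-1}),\\
\bG(\varrho,F)&=-P(\varrho/J)JF^{-T}.
\end{align*}
Both are smooth, and $\bA$ is symmetric in $(\xi,\zeta)$. To a vector field $v(t,y)$ we associate
\[
Y(t)=\int_0^tv\,d\tau,\qquad X={\rm id}+Y,\qquad H=\na Y,\qquad F=I+H,\qquad J=\det F .
\]
The Lagrangian form of \eqref{CNS}, integrated in time, is
\begin{equation}\label{Lag}
\rho_0v(t)=f_0+\dv\Phi(t),\qquad\Phi(t)=f+\int_0^t(A\na v+g)\,d\tau,
\end{equation}
with
\begin{equation}\label{coef}
A=\bA(\rho_0,F),\qquad g=\bG(\rho_0,F).
\end{equation}

\begin{Lemma}\label{L31}
Let $\rho_0>0$ and $\rho_0,1/\rho_0,f_0,f\in L^\infty$.

(a) If $(\rho,u)$ is a Lipschitz solution with flow $X$, then $v=u\circ X$ satisfies \eqref{Lag}--\eqref{coef} for a.e.\ $t$. Moreover $v\in L^2_TL^\infty$, $\na v\in L^1_TL^\infty$, $F$ stays in a compact subset of $\{\det>0\}$, and $\rho\circ X=\rho_0/J$.

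(b) If $v\in L^2_TL^\infty$ solves \eqref{Lag}--\eqref{coef} and $\|\na v\|_{L^1_TL^\infty}\le\frac12$, then $u=v\circ X^{-1}$ and $\rho=(\rho_0/J)\circ X^{-1}$ form a Lipschitz solution. Furthermore
\begin{equation}\label{Piola}
\rho u=\tilde f_0+\dv\tilde f,\qquad\text{where}\quad\Theta:=(\rho,\tilde f_0,\tilde f)=\big(J^{-1}(\rho_0,f_0,\Phi F^T)\big)\circ X^{-1}.
\end{equation}
\end{Lemma}

\pf In both cases $X(t,\cdot)$ is bi-Lipschitz, uniformly in $t$. By mollification, both weak formulations admit compactly supported test functions $\phi$ with $\na\phi\in L^\infty$ and $\p_t\phi\in L^2_TL^\infty$. This class is preserved by $\phi\mapsto\psi=\phi\circ X$, and
\[
\p_t\psi=(\p_t\phi+u\cdot\na\phi)\circ X,\qquad\na\psi=(\na\phi\circ X)F,\qquad\psi(0)=\phi(0).
\]
The change of variables $x=X(t,y)$ therefore turns the mass equation into $J\rho\circ X=\rho_0$. It turns the momentum equation into $\p_t(\rho_0v)=\dv(A\na v+g)$ with initial value $m_0$, which is \eqref{Lag}. Finally,
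\[
\int\rho u\cdot\phi\,dx=\int\rho_0v\cdot\phi(X)\,dy=\int\big(f_0\cdot\phi(X)-\Phi F^T:(\na\phi)(X)\big)dy,
\]
which gives \eqref{Piola}.\ef

From now on $c_0\le\rho_0\le c_1$, and $\nu>0$ is a lower bound for $\mu$ and $\lambda+2\mu$ on $[c_0,c_1]$. A constant is called \emph{structural} if it depends only on $N,\delta,\gamma,c_0,c_1,\nu$ and on an upper bound for the $C^1$ norms of $\mu,\lambda,P$ on $[2^{-N}c_0,2^Nc_1]$. The letter $C$ denotes structural constants. On $[c_0,c_1]\times\{|F-I|\le\frac12\}$, the bounds and the Lipschitz constants of $\bA$ and $\bG$ are structural. By Plancherel's theorem,
\begin{equation}\label{ell}
\int\bA(\varrho,I)\na z:\na z\,dy\ge\nu\|\na z\|_2^2\qquad\text{for constant }\varrho\in[c_0,c_1]\text{ and }z\in H^1(\R^N).
\end{equation}

\section{Energy estimate for the linearized momentum equation}

In Sections 4 and 5 we regard $A$ and $g$ in \eqref{Lag} as given. We make the following assumptions, where $\eta\in(0,1)$ is a small structural constant.

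\medskip
\noindent(H1) There is $\ell\in(0,1]$ such that $T\le\eta^2\ell^2$, and $|\rho_0(y)-\rho_0(y')|\le\eta$ whenever $|y-y'|\le\ell$.

\smallskip
\noindent(H2) $A$ is symmetric, $A(t)=\bA(\rho_0,I)+\int_0^t\p_tA\,d\tau$, and $\int_0^T\|\p_tA\|_\infty dt\le\eta$.
\medskip

\noindent They imply that
\begin{equation}\label{near}
|\rho_0(y)-\rho_0(x)|+|A(t,y)-\bA(\rho_0(x),I)|\le C\eta\qquad\text{if }|y-x|\le\ell .
\end{equation}
In this section the constants $C$ do not depend on $\eta$. Introduce
\[
w(y)=r^{-N}\Big(1+\eta\frac{|y-x|}r\Big)^{-N-2},\qquad\|h\|_{x,r}^2=\int|h|^2w\,dy .
\]
Then $|\na w|\le C\eta r^{-1}w$. The norms $\|\cdot\|_{x,r}$ all define the same Hilbert space $\cH$, which contains $L^\infty$.

Take a partition of unity $\sum\chi_i^2=1$ subordinate to balls of radius $\ell$, with $\sum|\na\chi_i|^2\le C\ell^{-2}$. Applying \eqref{ell} and \eqref{near} to $\chi_iz\sqrt w$ and summing, we obtain for small $\eta$ the G\aa rding inequality
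\begin{equation}\label{Gar}
\int(A\na z:\na z)\,w\,dy\ge\frac\nu2\|\na z\|_{x,r}^2-C\big(\ell^{-2}+\eta^2r^{-2}\big)\|z\|_{x,r}^2 .
\end{equation}

\begin{Proposition}\label{P41}
Assume (H1) and (H2) with $\eta$ small. Let $v,b\in L^2_T\cH$, $\na v,g\in L^1_T\cH$ and $f\in\cH$ satisfy
\[
\rho_0v(t)=b(t)+\dv\Big(f+\int_0^t(A\na v+g)\,d\tau\Big)\quad\text{for a.e. }t .
\]
Then for all $x$, $r$ and $t\le\min(T,r^2)$,
\[
\Big(\int_0^t\|v\|_{x,r}^2d\tau\Big)^{\frac12}+\sup_{\tau\le t}\|H(\tau)\|_{x,r}\le C\cR,\qquad
\cR=\Big(\int_0^t\|b\|_{x,r}^2d\tau\Big)^{\frac12}+\|f\|_{x,r}+\int_0^t\|g\|_{x,r}d\tau .
\]
\end{Proposition}

\pf Denote the two terms on the left by $V$ and $S$. They are finite. Since $\na v=\p_tH$, an integration by parts in time gives
\begin{equation}\label{ibp}
\rho_0v=b+\dv(AH+G),\qquad G=f+\int_0^t(g-\p_tA\,H)\,d\tau .
\end{equation}
By (H2),
\[
\sup_{\tau\le t}\|G\|_{x,r}+\int_0^t\|\p_tG\|_{x,r}d\tau\le C(\cR+\eta S).
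\]
Test \eqref{ibp} with $vw$, which is allowed for a.e.\ time, and integrate over $(0,t')$ with $t'\le t$. As $A$ is symmetric and $H(0)=0$, we get
\begin{multline*}
\int_0^{t'}\!\!\int\rho_0|v|^2w+\int\Big(\frac12AH:H+G:H\Big)(t')\,w\\
=\int_0^{t'}\!\!\int\Big(\frac12\p_tA\,H:H+\p_tG:H+b\cdot v\Big)w-\int_0^{t'}\!\!\int(AH+G):(v\otimes\na w).
\end{multline*}
The last term is at most $C\eta r^{-1}\sqrt t\,(S+\cR)V\le C\eta(S+\cR)V$. The other terms on the right, and the term containing $G:H$, are at most $C(\cR+\eta S)S+\cR V$. Since $\|Y(t')\|_{x,r}^2\le tV^2$, \eqref{Gar} and (H1) give
\[
\int(AH:H)(t')\,w\ge\frac\nu2\|H(t')\|_{x,r}^2-C\eta^2V^2 .
\]
Taking the supremum over $t'$, we obtain $V^2+S^2\le C\cR(V+S)+C\eta(V^2+S^2)$. The result follows for small $\eta$.\ef

\section{Pointwise estimates for the linearized momentum equation}

Let $Q_r(t,x)=(t-r^2,t)\times B(x,r)$ and $Q_r=Q_r(0,0)$.

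\begin{Lemma}\label{L51}
There are structural constants $\theta\in(0,\frac14)$, $\ve_0\in(0,1)$ and $C$ with the following property. Suppose that $|\rho_0-\varrho|+|A-\bA(\varrho,I)|\le\ve_0$ on $Q_1$ for a constant $\varrho\in[c_0,c_1]$, where $\rho_0$ is independent of time. Suppose that $z,\na z,h\in L^2(Q_1)$ and
\begin{equation}\label{loc}
\p_t(\rho_0z)-\dv(A\na z)=\dv h .
\end{equation}
Put $U=[z]_{Q_1}+\ve_0^{-1}[h]_{Q_1}$. Then there is an affine map $L=L(y)$ such that
\[
[\na z]_{Q_{1/2}}+|L(0)|+|\na L|\le CU,\qquad\theta^{-1}[z-L]_{Q_\theta}\le\theta^\gamma U .
\]
\end{Lemma}

\pf We may assume $U=1$. The bound for $\na z$ is Caccioppoli's inequality. It is obtained by testing with $z\chi^2$ for a cutoff $\chi$, after averaging in time, and using \eqref{ell} with $\ve_0$ small.

Consider a solution $z$ of $\varrho\p_tz=\dv(\bA(\varrho,I)\na z)$ in $Q_{1/2}$ with $[z]_{Q_{1/2}}\le2^{N+2}$. By interior regularity for this constant coefficient parabolic system, the map $L(y)=z(0,0)+\na z(0,0)y$ satisfies $|L(0)|+|\na L|\le C_1$ and $|z-L|\le C_1\theta^2$ on $Q_\theta$ for all $\theta<\frac14$. Fix $\theta$ such that $C_1\theta\le\frac12\theta^\gamma$.

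Suppose that no $\ve_0$ works. Then there are $z_n,h_n,\rho_n,A_n,\varrho_n$, corresponding to $\ve_n\to0$, for which no $L$ with $|L(0)|+|\na L|\le C_1$ satisfies the second inequality. On $Q_{1/2}$, $z_n$ is bounded in $L^2H^1$ and $\p_t(\rho_nz_n)$ is bounded in $L^2H^{-1}$. By the Aubin-Lions lemma, $\rho_nz_n$ is relatively compact in $L^2H^{-1}$. Since $(\rho_n-\varrho_n)z_n\to0$ in $L^2$, so is $z_n$. Together with the bound in $L^2H^1$, this shows that a subsequence of $z_n$ converges in $L^2(Q_{1/2})$. As $h_n\to0$ in $L^2$, the limit solves a constant coefficient system as above. Its affine map $L$ works for $z_n$ when $n$ is large, a contradiction.\ef

We now fix $\eta$ so that Proposition \ref{P41} holds and the right side of \eqref{near} is at most $\ve_0$. From here on the constants may depend on $\eta$.

\begin{Proposition}\label{P52}
There is a structural $\ve_1\in(0,1)$ with the following property. Assume (H1) and (H2). Let $Q=Q_r(t,x)\subset(0,T)\times\R^N$, and let $v,\na v,g\in L^2(Q)$ satisfy $\p_t(\rho_0v)=\dv(A\na v+g)$ in $Q$. Suppose that for a.e.\ $\tau$ and all $\sigma\le r$,
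\[
\osc(A(\tau);x,\sigma)+\osc(g(\tau);x,\sigma)\le\alpha(\sigma),
\]
where $\sigma^{-\delta}\alpha(\sigma)$ is nonincreasing. Put $\alpha_*(\sigma)=\int_0^\sigma\alpha(\sigma')\,d\sigma'/\sigma'$ and $W=r^{-1}[v]_Q$, and assume $\alpha_*(r)\le\ve_1$. Then for $\sigma\le r/2$,
\begin{equation}\label{i1}
\inf_{\xi}\,[\na v-\xi]_{Q_\sigma(t,x)}\le C\big((\sigma/r)^\gamma W+(1+W)\alpha(\sigma)\big),
\end{equation}
where $\xi$ ranges over constant matrices. If $(t,x)$ is a Lebesgue point of $(v,\na v)$ for parabolic cylinders, then also
\begin{align}
[\na v-\na v(t,x)]_{Q_\sigma(t,x)}&\le C\big((\sigma/r)^\gamma W+(1+W)\alpha_*(\sigma)\big),\label{i2}\\
r^{-1}|v(t,x)|+|\na v(t,x)|&\le C(W+\alpha_*(r)).\label{i3}
\end{align}
\end{Proposition}

\pf Let $r_k=\theta^kr$ and $Q^k=Q_{r_k}(t,x)$. We construct affine maps $L_k(y)$, starting with $L_0=0$. Since $\p_t(\rho_0L_k)=0$, the function $z=v-L_k$ solves \eqref{loc} in $Q^k$ with
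\[
h=\big(A-\langle A\rangle_{B(x,r_k)}\big)\na L_k+g-\langle g\rangle_{B(x,r_k)},\qquad[h]_{Q^k}\le\alpha(r_k)(1+|\na L_k|).
\]
Here the means are taken at fixed time. Put
\[
U_k=r_k^{-1}[v-L_k]_{Q^k}+\ve_0^{-1}\alpha(r_k)(1+|\na L_k|).
\]
As $r\le\ell$, we may apply Lemma \ref{L51} after rescaling. It provides $L_{k+1}$ such that
\begin{gather}
[\na v-\na L_k]_{Q_{r_k/2}(t,x)}+r_k^{-1}|(L_{k+1}-L_k)(x)|+|\na L_{k+1}-\na L_k|\le CU_k,\label{it}\\
U_{k+1}\le\theta^\gamma U_k+\ve_0^{-1}\alpha(r_{k+1})(1+|\na L_{k+1}|).\notag
\end{gather}
Let $M_k=\max_{i\le k}|\na L_i|$. We have $\alpha(r_i)\le\theta^{-(k-i)\delta}\alpha(r_k)$ for $i\le k$, and $\delta<\gamma$. The recursion therefore gives
\[
U_k\le\theta^{k\gamma}W+C(1+M_k)\alpha(r_k).
\]
Moreover $\sum_{i\ge k}\alpha(r_i)\le C\alpha_*(r_k)$. By \eqref{it}, $M_{k+1}\le CW+C(1+M_k)\alpha_*(r)$. If $\ve_1$ is small, induction yields $M_k\le C(W+\alpha_*(r))$ for all $k$. Hence
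\[
U_k\le\theta^{k\gamma}W+C(1+W)\alpha(r_k),\qquad\sum_{i\ge k}U_i\le C\theta^{k\gamma}W+C(1+W)\alpha_*(r_k).
\]
Given $\sigma$, choose $k$ with $\theta r_k<2\sigma\le r_k$. Then $\alpha(r_k)\le C\alpha(\sigma)$ and $\alpha_*(r_k)\le C\alpha_*(\sigma)$, and \eqref{i1} follows from \eqref{it}. At a Lebesgue point, $v(t,x)=\lim L_i(x)$ and $\na v(t,x)=\lim\na L_i$, because $U_i\to0$. Summing \eqref{it} from $k$, respectively from $0$, gives \eqref{i2} and \eqref{i3}.\ef

The following proposition is the main estimate of the paper. It is essential that its constant does not depend on $K$.

\begin{Proposition}\label{P53}
Let $e$ be the envelope of $\bd=(\rho_0,f_0,f)\in\cD$. Assume (H1), (H2), $g\in L^\infty$, and that for some $K\ge1$,
\begin{equation}\label{hypK}
\osc A(t)+\osc g(t)\le Ke\quad(0\le t\le T),\qquad K\big(T+\bar E(\sqrt T)\big)\le\ve_1 .
\end{equation}
Let $v\in L^2_T\cH$, with $\na v\in L^1_T\cH$, solve \eqref{Lag}, where $f$ may be replaced by one of its mollifications. Suppose that $\na v$ is square integrable on compact subsets of $(0,T]\times\R^N$. Then the following hold with a structural constant $C_0$.

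(a) For a.e.\ $(t,x)$,
\[
t^{-\frac12}|v(t,x)|+|\na v(t,x)|\le C_0\big(t^{-1}e(x,\sqrt t)+KE(x,\sqrt t)\big).
\]
In particular $v\in L^2_TL^\infty$ and $\|\na v\|_{L^1_TL^\infty}\le3C_0\bar E(\sqrt T)$.

(b) For all $t\le T$, $x\in\R^N$ and $r>0$,
\[
\osc(H(t);x,r)+\osc(\Phi(t);x,r)\le C_0e(x,r).
\]

(c) For a.e.\ $t$, and for $x,x'$ outside a null set with $|x-x'|\le\sigma\le\sqrt t/4$,
\[
|\na v(t,x)-\na v(t,x')|\le\Omega(t,x,\sigma)+\Omega(t,x',\sigma),
\]
where
\[
\Omega(t,x,\sigma)=C_0\Big(\frac\sigma{\sqrt t}\Big)^\gamma\frac{e(x,\sqrt t)}t+C_0K\Big(1+\frac{\bar e(\sqrt t)}t\Big)E(x,\sigma).
\]
\end{Proposition}

\pf We first note that
\begin{equation}\label{tail}
\osc h\le e\quad\Longrightarrow\quad\|h-\langle h\rangle_{B(x,r)}\|_{x,r}\le Ce(x,r).
\end{equation}
Indeed, $[h-\langle h\rangle_{B(x,r)}]_{B(x,2^kr)}\le C\sum_{i\le k}e(x,2^ir)\le C2^{k\delta}e(x,r)$, while the integral of $w$ over $\{|y-x|\ge2^{k-1}r\}$ is at most $C4^{-k}$.

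Equation \eqref{Lag} is unchanged if we subtract from $f$ and $g(t)$ their means on $B(x,r)$. For $t\le\min(T,r^2)$ we have $\sqrt t\le r^\delta$ and $Kt\le1$. Hence Proposition \ref{P41}, Lemma \ref{L23}(a) and \eqref{tail} give
\begin{equation}\label{Carl}
\Big(\int_0^t\|v\|_{x,r}^2d\tau\Big)^{\frac12}+\|H(t)\|_{x,r}\le Ce(x,r),\qquad t\le\min(T,r^2).
\end{equation}

Now apply Proposition \ref{P52} on $Q_{\sqrt t/2}(t,x)$ with $\alpha=Ke(x,\cdot)$. By \eqref{Carl} with $r=\sqrt t$, we have $W\le Ct^{-1}e(x,\sqrt t)$. So \eqref{i3} is the pointwise bound in (a). The rest of (a) follows from $\int_0^T\bar e(\sqrt t)\,dt/t=2\bar E(\sqrt T)$ and $\bar e\le\bar E$. Part (c) follows from \eqref{i2} at $x$ and $x'$, since $Q_\sigma(t,x)$ and $Q_\sigma(t,x')$ overlap in a fixed fraction of their volume.

To prove (b), let first $t\le16r^2$. The bound for $H$ follows from \eqref{Carl} at the scale $4r$. So does the bound for $\Phi$, because $\Phi=f+\int_0^tg+AH-\int_0^t\p_tA\,H$.

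If $t>16r^2$, it remains to estimate the contribution of $(16r^2,t)$. Cover this interval by the disjoint intervals $I_i=(t_i-r^2,t_i]$, where $t_i=t-ir^2>16r^2$, $i=0,1,\dots$. By \eqref{i1} at $(t_i,x)$ with $\sigma=r$, the Cauchy-Schwarz inequality and \eqref{slow},
\begin{align*}
\int_{I_i}\osc(\na v(\tau);x,r)\,d\tau
&\le C\int_{I_i}\Big\{\Big(\frac r{\sqrt\tau}\Big)^\gamma\frac{e(x,\sqrt\tau)}\tau+\Big(1+\frac{\bar e(\sqrt\tau)}\tau\Big)Ke(x,r)\Big\}d\tau\\
&\le Ce(x,r)\int_{I_i}\Big\{\Big(\frac r{\sqrt\tau}\Big)^{\gamma-\delta}\frac1\tau+K\Big(1+\frac{\bar e(\sqrt\tau)}\tau\Big)\Big\}d\tau .
\end{align*}
Summing over $i$ and using \eqref{hypK}, we get
\[
\int_{16r^2}^t\osc(\na v(\tau);x,r)\,d\tau\le Ce(x,r).
\]
This proves the bound for $H$. Finally, $\osc(A\na v+g)\le C\osc\na v+CK(1+\|\na v\|_\infty)e$ by \eqref{o2}. By (a) and \eqref{hypK}, the integral of this over $(16r^2,t)$ is at most $Ce(x,r)$. This proves the bound for $\Phi$.\ef

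\section{The proof of existence}

Let $\bd=(\rho_0,f_0,f)\in\cD$ with $c_0\le\rho_0\le c_1$. We shall construct a solution on $[0,T]$ whenever
\begin{equation}\label{time}
\ell+\bar E(4\ell)\le\ve_2,\qquad T=\eta^2\ell^2,
\end{equation}
where $\ve_2\le\frac14$ is a small structural constant. Such an $\ell>0$ exists by Lemma \ref{L23}(b). If $\ve_2$ is small, (H1) holds by Lemmas \ref{L21}(a) and \ref{L23}(a).

\medskip
\noindent{\bf Step 1.} The approximate solutions and their uniform estimates
\smallskip

Since $f$ is uniformly continuous, it has mollifications $f^n$ with $\|f^n-f\|_\infty\le2^{-n}$. Let $v^0=0$, and suppose that $v^n$ satisfies
\begin{equation}\label{ind}
\|\na v^n\|_{L^1_TL^\infty}\le\eta_1,\qquad\osc H^n(t)\le C_0e\quad(0\le t\le T).
\end{equation}
Here $C_0$ is the constant of Proposition \ref{P53}, and $\eta_1\le\frac12$ is a small structural constant. Put $A^n=\bA(\rho_0,I+H^n)$ and $g^n=\bG(\rho_0,I+H^n)$. Then $\|\p_tA^n\|_\infty\le C\|\na v^n\|_\infty$, so (H2) holds if $\eta_1$ is small. By \eqref{o2},
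\[
\osc A^n(t)+\osc g^n(t)\le Ke,\qquad K=C(1+C_0).
\]
Let $v^{n+1}$ be the solution of
\[
\rho_0\p_tv^{n+1}=\dv(A^n\na v^{n+1}+g^n),\qquad\rho_0v^{n+1}(0)=f_0+\dv f^n\in L^\infty,
\]
with $v^{n+1}\in C([0,T];\cH)$ and $\na v^{n+1}\in L^2_T\cH$. It exists by the variational theorem of J.-L.~Lions \cite[Chapter 3]{LM}. Indeed, on the space $\{z:z,\na z\in\cH\}$ the form $\int A^n\na z:\na(\phi w)$ is bounded, and by \eqref{Gar} it is coercive after adding a multiple of the pivot scalar product $\int\rho_0z\cdot\phi\,w$.

Choose $\ve_2$ so small that $K(T+\bar E(\sqrt T))\le\ve_1$ and $3C_0\bar E(\sqrt T)\le\eta_1$. Then Proposition \ref{P53} applies to $v^{n+1}$ and shows that it satisfies \eqref{ind}. Thus the sequence is well defined, and all its terms satisfy the bound of Proposition \ref{P53}(a).

\medskip
\noindent{\bf Step 2.} Convergence
\smallskip

For $n\ge1$, $z=v^{n+1}-v^n$ satisfies
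\[
\rho_0z=\dv\Big(f^n-f^{n-1}+\int_0^t\big(A^n\na z+(A^n-A^{n-1})\na v^n+g^n-g^{n-1}\big)d\tau\Big).
\]
Let
\[
D_n=\sup_x\Big\{\Big(\int_0^T\|v^{n+1}-v^n\|_{x,1}^2dt\Big)^{\frac12}+\sup_{t\le T}\|H^{n+1}-H^n\|_{x,1}\Big\}<\infty .
\]
Proposition \ref{P41} with $r=1$ gives $D_n\le C2^{-n}+C(\eta_1+T)D_{n-1}$. We take $\eta_1$, and then $\ve_2$, so small that $C(\eta_1+T)\le\frac12$. Then $\sum D_n<\infty$. Hence $v^n\to v$ in $L^2_T\cH$ and $H^n\to H$ in $C([0,T];\cH)$, and $A^n$, $g^n$ converge in $C([0,T];\cH)$ to the coefficients \eqref{coef}.

The functions $\|\na v^n(t)\|_\infty$ have a common majorant which is integrable on $(0,T)$ and bounded on $(\tau,T)$ for every $\tau>0$. So $\na v^n\to\na v$ weakly-$*$ on $(\tau,T)\times\R^N$, and the contribution of $(0,\tau)$ to $\int_0^tA^n\na v^{n+1}$ is uniformly small as $\tau\to0$. We can therefore pass to the limit. The field $v$ solves \eqref{Lag}--\eqref{coef} and satisfies \eqref{ind}, and Proposition \ref{P53} applies to it. Lemma \ref{L31}(b) gives a Lipschitz solution $(\rho,u)$. If $\eta_1$ is small, then $J\le2$, so $\rho\ge c_0/2$.

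\medskip
\noindent{\bf Step 3.} The proof of Theorem \ref{T2}(a)
\smallskip

Let $\Theta$ be given by \eqref{Piola}. We have $\|\Phi\|_\infty\le\|f\|_\infty+C$. By Proposition \ref{P53}(b), \eqref{o2} and \eqref{o3},
\begin{equation}\label{Theta}
\osc(\Theta(t);X(t,y),r)\le Me(y,r),\qquad M=C(1+\|\bd\|_\infty).
\end{equation}
In particular $\Theta(t)$ is uniformly continuous, uniformly in $t$. Since $Y$, $H$ and $\Phi$ belong to $C([0,T];L^\infty)$, so does $\Theta$. Lemma \ref{L24}, applied to $\Theta(t_n)$ with $t_n\to t$, shows that $\Theta\in C([0,T];\cD)$. By \eqref{Piola}, $(\rho,\rho u)\in C([0,T];\cD\times\cD^{-1})$.

\medskip
\noindent{\bf Step 4.} The proof of Theorem \ref{T1}(a)
\smallskip

Let first $p>N$, and put $s=N/p<\delta$. We take $f_0=0$ and $f=\na\Delta^{-1}m_0\in\dot B^s_{p,1}$. By Lemma \ref{L23}(c), the function $a(r)=r^{-s}\|e(\cdot,r)\|_p$ belongs to $L^1(dr/r)$. In this step, $C'$ may depend on $p$ and on the data.

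Proposition \ref{P53}(a) and Lemma \ref{L23}(c) give
\begin{equation}\label{Lp}
t^{-\frac12}\|v(t)\|_p+\|\na v(t)\|_p\le C't^{\frac s2}\big(t^{-1}a(\sqrt t)+1\big).
\end{equation}
Hence $H(t)\in L^p$. Being uniformly continuous, $H(t)$ vanishes at infinity, and so does $\rho(t)-\bar\rho$. By \eqref{Theta} and Lemmas \ref{L21}(b) and \ref{L24}, $\rho-\bar\rho$ is continuous in time with values in $\dot B^s_{p,1}$, and so is $\tilde f$ modulo constants. Since $\rho u=\dv\tilde f$, we get $(\rho-\bar\rho,\rho u)\in C([0,T];\cB_p)$.

Next we estimate $\na v$ by differences, as in Lemma \ref{L21}(b). We use Proposition \ref{P53}(c) for $\sigma\le\sqrt t/4$, and \eqref{Lp} for larger $\sigma$. As $\gamma>s$ and $E\in Z_p$,
\begin{align*}
\|\na v(t)\|_{\dot B^s_{p,1}}&\le C'\int_0^{\sqrt t/4}\sigma^{-s}\|\Omega(t,\cdot,\sigma)\|_p\frac{d\sigma}\sigma+C't^{-\frac s2}\|\na v(t)\|_p\\
&\le C'\Big(\frac{a(\sqrt t)}t+1+\frac{\bar e(\sqrt t)}t\Big).
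\end{align*}
The right side is integrable on $(0,T)$. Now $\na u=(\na v\,F^{-1})\circ X^{-1}$, and $F^{-1}-I$ is bounded in $\dot B^s_{p,1}$ by Proposition \ref{P53}(b). The algebra $\dot B^s_{p,1}$ is preserved by $X^{-1}$, by \eqref{o3} and Lemma \ref{L21}(b). Hence $u\in L^1(0,T;\dot B^{s+1}_{p,1})$.

For $1<p\le N$, existence is due to Chen, Miao and Zhang. Their result \cite[Theorem 1.2]{CMZ} states that data $(\rho_0-\bar\rho,u_0)\in\cB_p$ with $\rho_0\ge c_0$ generate a local solution with $(\rho-\bar\rho,u)\in C([0,T];\cB_p)$, $u\in L^1_T\dot B^{N/p+1}_{p,1}$ and $\rho\ge c_0/2$. In this range the product maps $\dot B^{N/p}_{p,1}\times\dot B^{N/p-1}_{p,1}$ into $\dot B^{N/p-1}_{p,1}$. So we may take $u_0=m_0/\rho_0$, and $\rho u\in C([0,T];\dot B^{N/p-1}_{p,1})$. By interpolation $u\in L^2_TL^\infty$, so this is a Lipschitz solution. In view of \eqref{chain}, we may decrease $T$ so that the solution of Step 2 also exists on $[0,T]$.

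\section{The proof of uniqueness and continuity}

\begin{Proposition}\label{P71}
For $i=1,2$, let $v^i$ be the Lagrangian velocity of a Lipschitz solution on $[0,T]$ with datum $\bd^i=(\rho_0^i,f_0^i,f^i)\in L^\infty$. Suppose that $\rho_0^1$ and $A^1$ satisfy (H1) and (H2). Then
\[
D(t):=\sup_x\Big\{\Big(\int_0^t\|v^1-v^2\|_{x,1}^2d\tau\Big)^{\frac12}+\sup_{\tau\le t}\|H^1-H^2\|_{x,1}\Big\}\le C'\|\bd^1-\bd^2\|_\infty
\]
for $t\le T$. Besides structural constants, $C'$ depends only on the constitutive laws and on bounds for $(\rho_0^i)^{\pm1}$, $(F^i)^{\pm1}$, $\|v^2\|_{L^2_TL^\infty}$ and $\|\na v^2\|_{L^1_TL^\infty}$.
\end{Proposition}

\pf By Lemma \ref{L31}(a), $z=v^1-v^2$ satisfies
\[
\rho_0^1z=f_0^1-f_0^2-(\rho_0^1-\rho_0^2)v^2+\dv\Big(f^1-f^2+\int_0^t\big(A^1\na z+(A^1-A^2)\na v^2+g^1-g^2\big)d\tau\Big).
\]
Since $\bA$ and $\bG$ are Lipschitz on compact sets, $|A^1-A^2|+|g^1-g^2|\le C'(|\rho_0^1-\rho_0^2|+|H^1-H^2|)$. Proposition \ref{P41} with $r=1$ gives
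\[
D(t)\le C'\|\bd^1-\bd^2\|_\infty+C'\int_0^t(1+\|\na v^2\|_\infty)D(\tau)\,d\tau .
\]
As $D$ is bounded, Gronwall's lemma completes the proof.\ef

The solution of Section 6 satisfies (H1) and (H2). Thus any Lipschitz solution on $[0,T]$ with the same data has the same Lagrangian velocity, hence the same flow, velocity and density. This proves part (b) of Theorems \ref{T1} and \ref{T2}.

We turn to part (c). Use the structural constants corresponding to $c_0/2$ and $2c_1$, and choose $\ell$ with strict inequality in \eqref{time}. By Lemma \ref{L23}(b), the same $\ell$ and $T$ work for all data close to $\bd$ in $\cD$.

Consider a convergent sequence of initial values in the resulting neighbourhood. We can represent it by data $\bd_n\to\bd$ in $\cD$, where $\bd$ now denotes the limit; \eqref{time} holds for $\bd$ and for all large $n$. In the Besov case we take $f_{0,n}=0$ and $f_n=\na\Delta^{-1}m_{0,n}$, so that $\|\bd_n-\bd\|_{\dot B^{N/p}_{p,1}}\to0$. By Proposition \ref{P71},
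\[
\sup_{t,x}\big(\|Y_n-Y\|_{x,1}+\|H_n-H\|_{x,1}\big)\to0 .
\]
The maps $Y_n(t)$ are uniformly Lipschitz, and the maps $H_n(t)$ are uniformly equicontinuous by Proposition \ref{P53}(b). Hence $Y_n\to Y$ and $H_n\to H$ uniformly on $[0,T]\times\R^N$. It follows that $X_n^{-1}\to X^{-1}$ uniformly. The identity
\[
\Phi_n-\Phi=f_n-f+A_n(H_n-H)+\int_0^t\big((A_n-A)\na v+g_n-g-\p_tA_n\,(H_n-H)\big)d\tau
\]
shows that $\Phi_n\to\Phi$ uniformly too.

Consequently, $\Theta_n(t_n)\to\Theta(t)$ uniformly in space whenever $t_n\to t$. By \eqref{Theta} and Lemma \ref{L24}, this convergence holds in $\cD$, and in the Besov case in the seminorm of $\dot B^{N/p}_{p,1}$. Since $[0,T]$ is compact and $\Theta$ is continuous in time, $\Theta_n\to\Theta$ in these norms uniformly in $t$. By \eqref{Piola}, this proves part (c) of both theorems.\ef

\section{The proof of ill-posedness}

After rescaling $\rho$ and the constitutive laws, we may assume $\bar\rho=1$. Let $\be_1,\be_2$ be the first two coordinate vectors.

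\medskip
\noindent{\bf Proof of Theorem \ref{T3}(a).} Let $\beta(x_1)=\int_{-\infty}^{x_1}\psi$, where $\psi$ is a real Schwartz function with integral $1$ and spectrum in $[-\frac1{16},\frac1{16}]$. Let $\chi$ be a real Schwartz function on $\R^N$ with $\chi(0)=1$ and spectrum in $B(0,\frac1{16})$. For $R\ge1$ and $0<\ve\le1$, put
\[
b_R(x)=\beta(x_1)\chi(x/R),\qquad U_0=\ve\,b_R(x)\cos x_1\;\be_1 .
\]
Then $U_0$ is a Schwartz field with spectrum in $\{\frac78\le|\xi|\le\frac98\}$, and $\|U_0\|_{\dot B^{-1}_{\infty,1}}\le C\ve$.

Let $(\rho,u)$ be the solution of \eqref{CNS} with pressure $4^{-n}P$ and datum $(1,U_0,0)$. Its envelope is at most $Cr^\delta$. So its existence time and all the constants $C$ below are independent of $n\ge0$, $R$ and $\ve$.

The field $z=v-U_0$ solves \eqref{Lag} with $f_0=f=0$ and with $g$ replaced by $\tilde g=g+A\na U_0$. We have $|\tilde g|\le C$ and $\osc A+\osc\tilde g\le Cr^\delta$. Proposition \ref{P41} gives $\big(\int_0^t\|z\|_{x,\sqrt t}^2d\tau\big)^{1/2}\le Ct$. So Proposition \ref{P52} applies to $z$ on $Q_{\sqrt t/2}(t,x)$ with $W\le C$, for $t$ in a fixed interval $(0,T_1]$. By \eqref{i3}, $|z|\le C\sqrt t$ and $|\na z|\le C$. In Eulerian coordinates this gives
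\[
|\na u|\le C,\qquad|\rho-1|\le Ct,\qquad|u-U_0|\le C\sqrt t\qquad(0<t\le T_1).
\]
Integrating the momentum equation, we obtain
\[
\rho u(t)=U_0-t\dv(U_0\otimes U_0)+\int_0^t\big(\dv(2\mu(1)D(u))+\lambda(1)\na\dv u\big)d\tau+\dv\cR(t),
\]
with $\|\cR(t)\|_\infty\le Ct^{3/2}$. For $j\le-3$ we have $\Delta_jU_0=0$ and $\Delta_j(U_0\otimes U_0)=\frac12\ve^2\Delta_j(b_R^2)\,\be_1\otimes\be_1$. By Bernstein's inequality,
\begin{equation}\label{low}
2^{-j}\|\Delta_j(\rho u)(t)\|_\infty\ge t\Big(\frac{\ve^2}22^{-j}\big|\Delta_j\p_1(b_R^2)(0)\big|-C2^j-C\sqrt t\Big).
\end{equation}
For fixed $j$, as $R\to\infty$,
\[
2^{-j}\Delta_j\p_1(b_R^2)(0)\longrightarrow\frac1{2\pi}\int_\R\varphi(\xi\be_1)\,\widehat{(\beta^2)'}(2^j\xi)\,d\xi .
\]
Since $(\beta^2)'$ has integral $1$, this limit tends to $\kappa=\frac1{2\pi}\int_\R\varphi(\xi\be_1)\,d\xi>0$ as $j\to-\infty$.

We can therefore fix $t_1\in(0,T_1]$ and $j_0\ge3$, depending on $\ve$ but not on $n$, and then choose $R=R(n)$, so that the right side of \eqref{low} at $t=t_1$ is at least $\kappa\ve^2t_1/8$ for all $-n\le j\le-j_0$.

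Apply \eqref{scal} with $\Lambda=2^n$. We get the unique Lipschitz solution of \eqref{CNS} on $[0,t_*]$, $t_*=4^{-n}t_1$, with pressure $P$ and initial momentum $m_0=2^nU_0(2^n\cdot)$. We still have $\|m_0\|_{\dot B^{-1}_{\infty,1}}\le C\ve$, while the rescaled solution satisfies
\[
\sum_{j\ge0}2^{-j}\|\Delta_j(\rho u)(t_*)\|_\infty\ge(n-j_0)\,\kappa\ve^2t_1/8 .
\]
Taking $n$ large and renaming $\ve$ completes the proof.\ef

\noindent{\bf Proof of Theorem \ref{T3}(b).} Let
\[
\phi(x_1)=\tfrac12\,{\rm sgn}(x_1)\,\omega(|x_1|),\qquad f=\phi\;\be_2\otimes\be_1,\qquad m_0=\dv f=\phi'(x_1)\,\be_2 .
\]
By concavity, $f$ has modulus of continuity $\omega$. Suppose that there is a Lipschitz solution $(\rho,u)$ on some $[0,T]$. Since $\rho_0=1$ and $\|\p_tA\|_\infty$ is integrable, (H1) and (H2) hold after decreasing $T$.

By Proposition \ref{P71}, the solution coincides with its translates in $x_2,\dots,x_N$, so it depends only on $(t,x_1)$. For such solutions, the equations for $\rho$ and for the first component $u_1$ do not involve the other components. Thus $(\rho,u_1\be_1)$ is a Lipschitz solution with data $(1,0)$, and Proposition \ref{P71} gives $\rho=1$ and $u_1=0$. Hence $q=u_2\in L^2_TL^\infty$ solves $\p_tq=\mu(1)\p_1^2q$ with $q(0)=\phi'$. It is therefore the heat extension of $\phi'$.

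The function $\phi'$ is nonnegative and has integral $\omega(r)$ on $[-r,r]$. So $q(t,0)\ge C^{-1}t^{-1/2}\omega(\sqrt t)$. On the other hand, $\|\p_tq(t)\|_\infty\le Ct^{-1/2}\|\p_1q(t/2)\|_\infty$. Writing $q(t,0)=q(T,0)-\int_t^T\p_\tau q(\tau,0)\,d\tau$, we find
\[
\int_0^T\omega(\sqrt t)\frac{dt}t\le C\int_0^Tt^{-\frac12}q(t,0)\,dt\le C\sqrt T\,q(T,0)+C\int_0^T\|\p_1q(\tau/2)\|_\infty d\tau<\infty .
\]
This contradicts the assumption on $\omega$.\ef

\end{document}
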